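\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bI}{\mathbb{I}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
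\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\frb}{\mathfrak{b}}
\newcommand{\frB}{\mathfrak{B}}
\newcommand{\oP}{\overline{\mathcal{P}}}
\newcommand{\oL}{\overline{\mathcal{L}}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\mdiv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title[The many-body Stokes-Einstein law]{The Many-Body Stokes-Einstein Law for a Fluctuating Fluid-Rigid Body System via Energy Solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study finitely many rigid bodies of arbitrary shape and density that move freely in a bounded three-dimensional container filled with a Navier-Stokes fluid.
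The fluid sticks to all boundaries and is driven by the space-time white random stress of Landau and Lifshitz.
Its convective term is cut off at a molecular length and Wick ordered.
We first prove global existence and uniqueness in law for initial distributions with a bounded density with respect to the Gibbs measure.
We then keep the fluid fixed and let the size of the bodies and of the container tend to infinity.
The positions and orientations converge to Brownian dynamics with the exact Stokes mobility matrix and the thermal drift.
The viscosity in the limit is the Green-Kubo viscosity of the bulk fluid, which is strictly larger than the one in the equation.
Neither the noise nor the nonlinearity is assumed to be small.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we derive the Brownian motion of rigid bodies from the equations of the viscous fluid around them.
We begin with the model.
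The container $\cO\subset\R^3$ is a bounded $C^2$-domain.
The bodies $\cS_1,\dots,\cS_N$ are closures of bounded $C^2$-domains, and their mass densities lie between two positive constants.
In the configuration $q=(q_1,\dots,q_N)\in\bG\coloneqq SE(3)^N$, the $i$-th body occupies $\cS_i(q)\coloneqq q_i\cS_i$.
We assume that the open set
\[
Q\coloneqq\{q\in\bG:\text{the sets }\cS_i(q)\text{ are pairwise disjoint and contained in }\cO\}
\]
is not empty.
We write $\cS(q)$ for the union of the bodies, $\cF(q)\coloneqq\cO\setminus\cS(q)$ for the fluid domain, and $\rho_q$ for the density, which equals $1$ outside $\cS(q)$.
The forces $f_i$ and torques $t_i$ on the bodies derive from a potential $U\in C^\infty(Q)$ that is bounded from below and may be constant.
With $\D u\coloneqq\frac12(\nabla u+\nabla u^\top)$, the system in dimensionless form is
\begin{equation}\label{eq:system}
\left\{
\begin{aligned}
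\del_tu+\eps\mdiv(u\otimes u)&=\mdiv\bT,\quad\mdiv u=0,&&\text{in }\cF(q),\\
u&=\ell_i+\omega_i\times(x-h_i),&&\text{on }\del\cS_i(q),\\
u&=0,&&\text{on }\del\cO,\\
m_i\ell_i'+\int_{\del\cS_i(q)}\bT n\rd\Gamma&=\eps f_i,\quad h_i'=\eps\ell_i,\\
(\mathcal J_i\omega_i)'+\int_{\del\cS_i(q)}(x-h_i)\times\bT n\rd\Gamma&=\eps t_i,\quad O_i'=\eps\,\omega_i\times O_i.
\end{aligned}
\right.
\end{equation}
Here $h_i$, $O_i$, $m_i$ and $\mathcal J_i$ are the center of mass, orientation, mass and inertia tensor of the $i$-th body, and $n$ points into the body.
Following Landau and Lifshitz \cite{LL}, thermal motion enters only through the stress
\[
\bT=2\D u-p\Id+2\Xi,
\]
where $\Xi$ is a space-time white noise with values in the symmetric matrices.

In equilibrium, $u$ is a white noise in space, so $u\otimes u$ has no meaning.
In three dimensions, this singularity is supercritical, and the equation is understood with a molecular cutoff, see \cite{FNS,JP,KRYZ}.
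We fix a radial $\vartheta\in C_c^\infty(\R^3)$ with integral one and denote by $J$ the convolution with $\delta^{-3}\vartheta(\cdot/\delta)$, where $\delta\in(0,1]$.
We extend $u$ by the rigid velocities inside the bodies and by zero outside $\cO$.
In the weak formulation of \eqref{eq:system}, the term $\int u\otimes u:\D\vp$ is then replaced by
\begin{equation}\label{eq:B}
B(q,u;\vp)\coloneqq b(u,u;\vp)-\E_q[b(u,u;\vp)],\qquad b(u,w;\vp)\coloneqq\int_{\R^3}Ju\otimes Jw:\D J\vp\rd x .
\end{equation}
The expectation $\E_q$ refers to the thermal equilibrium in the configuration $q$.
The subtracted term vanishes in a fluid without boundaries.
In our setting, it is the only counterterm depending on $q$ alone for which the Gibbs measure is invariant.
From now on, \eqref{eq:system} is always read with \eqref{eq:B}.

Let us explain the two parameters.
Consider a fluid with density $\rho_0$, bare viscosity $\eta_0$, thermal energy $k_BT$ and cutoff length $l_0$, and let the bodies and the container have size of order $R$.
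We measure length in units of $R$, time in units of $\rho_0R^2/\eta_0$, velocity in units of $(k_BT/\rho_0R^3)^{1/2}$, and $U$ in units of $k_BT$.
This gives \eqref{eq:system} with
\begin{equation}\label{eq:scaling}
\delta=\frac{l_0}{R},\qquad\eps=\lambda\delta^{1/2},\qquad\lambda^2=\frac{\rho_0k_BT}{\eta_0^2l_0}.
\end{equation}
Large bodies in a given fluid thus correspond to $\delta\to0$ with $\lambda$ fixed.

Since Einstein \cite{Ein}, a large ball is expected to diffuse with coefficient $k_BT/(6\pi\eta_{\mathrm{eff}}R)$, where $\eta_{\mathrm{eff}}$ is the macroscopic viscosity.
For several bodies, the accepted model is the Brownian dynamics of Ermak and McCammon \cite{EM}.
Its diffusion matrix is proportional to the Stokes mobility matrix $M(q)$, and it contains a thermal drift proportional to $\mdiv M(q)$.
It is the basis of simulations of colloidal suspensions, see \cite{SBPD}.
Its derivations from fluctuating hydrodynamics are formal, and they neglect convection, see \cite{Zw,HML,Roux,Atz,DBDGD}.
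In the regime \eqref{eq:scaling}, however, convection changes the viscosity at leading order \cite{FNS}.

On the mathematical side, the deterministic problem is well studied, and we mention \cite{Fei,Tak}.
Stochastic fluid-structure interaction has been analyzed mostly for elastic walls, see \cite{KC,BHR} and the references there.
For rigid bodies, Brandt and Roy \cite{BR} studied local strong solutions for one ball in $\R^3$ with spatially regular noise.
They name fluctuating hydrodynamics as a motivation, and they leave open the case of general shapes and that of a bounded container, where collisions are an obstacle.
For the fluid alone on the torus, Kotitsas, Romito, Yang and Zhu \cite{KRYZ} proved that the large-scale fluctuations of the truncated equation are Gaussian with a renormalized viscosity.
Their work builds on Cannizzaro, Gubinelli and Toninelli \cite{CGT} and on Jin and Perkowski \cite{JP}.
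A Langevin equation for a convex body was derived in \cite{DGL} from an ideal gas, a setting without viscosity or hydrodynamic interactions.

We prove two results.
The first one states that \eqref{eq:system} is globally well-posed in law, for all $\eps$ and $\delta$, and that the bodies never collide.
The second and main one states that in the limit \eqref{eq:scaling}, the process $q(t/\eps^2)$ converges to the diffusion with generator
\[
\frac1{\eta(\lambda)}\,e^{U}\mdiv\bigl(e^{-U}M\nabla\,\cdot\,\bigr).
\]
The factor $\eta(\lambda)>1$ is given by a Green-Kubo formula for the fluid without bodies or walls.
This holds for every $\lambda>0$.
We know of no earlier rigorous derivation of Brownian dynamics for freely moving no-slip bodies from fluctuating hydrodynamics, even if convection is neglected.

Our notion of solution is a variant of the energy solutions of \cite{GoJ,GuJ}.
Their uniqueness theory was developed in \cite{GP} and, on a fixed Hilbert space, in \cite{GPP}.
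Here the space of velocities moves with $q$, and the generator contains a derivative in $q$ that the dissipation does not control.
The usual change of variables to a fixed domain is not unitary, so its norm on the $n$-th Wiener chaos grows exponentially in $n$.
We correct it to a unitary map that still preserves the no-slip condition.
This makes a commutator argument of Friedrichs type possible, and it gives an energy identity for the Kolmogorov equation.

For the limit, we use the fluctuation-dissipation method of Landim and Yau \cite{LY} and the graded sector condition of \cite{SVY}, in the form given in \cite{HTV}.
In contrast to \cite{CGT,KRYZ}, our correctors have compact support on the molecular scale.
They can therefore be placed inside the moving fluid domain, and no boundary layer has to be analyzed.

The paper is structured in the following way.
Section~\ref{sec:prelim} sets up the Gibbs measure and the geometric tools, and Section~\ref{sec:main} states the main results.
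We construct the transition semigroup in Section~\ref{sec:Kolm}, and the effective viscosity and the correctors in Section~\ref{sec:visc}.
Section~\ref{sec:proofs} contains the proofs of the main results, and Section~\ref{sec:concl} discusses their limitations.

\section{Gibbs measure, changes of variables and the mobility matrix}\label{sec:prelim}

This section fixes the notation and provides three deterministic lemmas.

\subsection{Preliminaries}\label{ssec:prelim}
The Lie algebra of $\bG$ consists of the $N$-tuples of rigid velocity fields on $\R^3$.
We identify it with $\R^{6N}$ by means of a basis $(\xi_j)$, and we set
\[
\del_jk(q)\coloneqq\tfrac{\mathrm d}{\mathrm dt}k(\exp(t\xi_j)q)\big|_{t=0},\qquad\del k\coloneqq(\del_jk)_j .
\]
These derivatives are antisymmetric for the left Haar measure $\mathrm dq$.
After adding a constant to $U$, the measure $m\coloneqq e^{-U}\mathrm dq$ is a probability measure on the relatively compact set $Q$.
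We write $\mdiv_mX\coloneqq\sum_j\del_jX_j-X\cdot\del U$.

Let $\cV_q$ be the set of divergence-free $\vp\in C_c^\infty(\cO)^3$ with $\D\vp=0$ near $\cS(q)$.
Its closures in $L^2$ and $H^1$ are denoted by $H_q$ and $V_q$.
They carry the inner products
\[
\la\vp,\psi\ra_q\coloneqq\int\rho_q\,\vp\cdot\psi\rd x\quad\text{and}\quad a(\vp,\psi)\coloneqq2\int\D\vp:\D\psi\rd x=\int\nabla\vp:\nabla\psi\rd x,
\]
and we write $\|\vp\|_V^2\coloneqq a(\vp,\vp)$.
We denote by $v(\vp)\in\R^{6N}$ the tuple of rigid fields that agree with $\vp$ on the bodies.
Uniformly in $q\in Q$, we have
\begin{equation}\label{eq:poincare}
|v(\vp)|\le C\|\vp\|_{H_q}\quad\text{and}\quad\|\vp\|_{H_q}\le C\|\vp\|_V .
\end{equation}
Moreover, $\la\vp,\psi\ra_q=\int\vp\cdot\psi\rd x+\bI_q(v(\vp),v(\psi))$, where $\bI_q(\xi,\xi')\coloneqq\int_{\cS(q)}(\rho_q-1)\,\xi\cdot\xi'\rd x$ is smooth in $q$.

The state space is the Polish space
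\[
\cX\coloneqq\{(q,u)\in Q\times H^{-2}(\R^3)^3:\mdiv u=0,\ \supp u\subset\overline\cO,\ \D u=0\text{ in the interior of }\cS(q)\}.
\]
On $\cX$, the quantities $v(u)$ and $\la u,\vp\ra_q$ for $\vp\in\cV_q$ still make sense.
Let $\gamma_q$ be the white noise on $H_q$, that is, the law of $\sum_kg_ke_k$ for an orthonormal basis $(e_k)$ of $H_q$ and independent standard Gaussians $g_k$.
We write $\E_q$ for its expectation.
The \emph{Gibbs measure} is
\[
\mu(\mathrm dq,\mathrm du)\coloneqq m(\mathrm dq)\,\gamma_q(\mathrm du).
\]
It does not depend on $\eps$ or $\delta$.
The symbols $\la\cdot,\cdot\ra$ and $\|\cdot\|$ refer to $L^2(\mu)$.

A \emph{test field} is a map $\vp\in C_c^\infty(Q\times\cO)^3$ that is divergence-free in $x$ and satisfies $\D\vp=0$ near $\{(q,x):x\in\cS(q)\}$.
Then $\Delta\vp$ and $\del_j\vp$ are test fields too, and $v(\del_j\vp)=\del_jv(\vp)$.
We abbreviate $u(\vp)\coloneqq\la u,\vp(q)\ra_q$.
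Let $\cC$ be the algebra of functions
\begin{equation}\label{eq:cyl}
F=\Phi(q,u(\vp_1),\dots,u(\vp_l)),
\end{equation}
where the $\vp_i$ are test fields, and $\Phi$ is smooth, has polynomially bounded derivatives of all orders, and vanishes for $q$ outside a compact subset of $Q$.
By $\Phi_i$ and $\Phi_{ik}$ we denote its derivatives in the last $l$ variables.
The subalgebra where $\Phi$ is a polynomial in these variables is called $\cP$.
We set
\[
DF\coloneqq\sum_i\Phi_i\vp_i(q),\qquad D_jF\coloneqq v_j(DF),\qquad\la F,G\ra_1\coloneqq\int a(DF,DG)\rd\mu .
\]
For fixed $q$, the operator $D$ is the Malliavin derivative, see \cite{Nua}, and $\E_q[v_j(u)F]=\E_q[D_jF]$.
By Gaussian integration by parts, $\la\cdot,\cdot\ra_1$ is closable.
Its closure is a Dirichlet form, whose domain we call $\cH$.
Note that $\|\cdot\|_1$ is a seminorm that vanishes on $L^2(m)\subset\cH$.
We put $\|h\|_{-1}\coloneqq\sup\{\la h,F\ra:F\in\cC,\ \|F\|_1\le1\}\in[0,\infty]$.
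For $f\in L^2(\mu)$, we have
\begin{equation}\label{eq:crit}
|\la f,h\ra|\le C\|h\|_{-1}\text{ for all }h\in L^2(\mu)\quad\Longrightarrow\quad f\in\cH .
\end{equation}
Indeed, if $S\ge0$ is the operator of the form, the choice $h=Se^{-2tS}f$ gives $\|e^{-tS}f\|_1\le C$ for all $t>0$.

Every $F\in L^2(\mu)$ has a chaos expansion $F=\sum_{n\ge0}I_n(F_n(q))$ with symmetric kernels $F_n(q)\in H_q^{\otimes n}$.
We call $n$ the \emph{degree}.
For $F\in\cH$,
\[
\|F\|^2=\int\sum_nn!\,\|F_n\|^2_{H_q^{\otimes n}}\rd m,\qquad\|F\|_1^2=\int\sum_nn\,n!\,\|F_n\|^2_{V_q\otimes H_q^{\otimes(n-1)}}\rd m .
\]
For $F\in\cP$, we define $\del_jF\coloneqq\sum_nI_n(\del_jF_n)$, where the kernels are viewed as functions on $Q\times\R^{3n}$.
We set $\|F\|_*\coloneqq\|F\|+\|F\|_1+\sum_j\|\del_jF\|$.
Finally, $\oP$ is the set of $\|\cdot\|_*$-limits of sequences in $\cP$ with bounded degrees and with $q$-supports in a fixed compact subset of $Q$.

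\subsection{A unitary change of variables}
Fix $q_0\in Q$, and write $H\coloneqq H_{q_0}$ and $V\coloneqq V_{q_0}$.
Below, $\cY$ is a small coordinate neighborhood of $q_0$, and all bounds are uniform on $\cY$.
The first lemma is the standard transformation to a fixed domain, see \cite{Tak}.

\begin{lem}\label{lem:P}
For $q\in\cY$, there are isomorphisms $P_q\colon H\to H_q$ that map $V$ onto $V_q$ and $\cV_{q_0}$ onto $\cV_q$, with the following properties.
The form $g_q\coloneqq\la P_q\cdot,P_q\cdot\ra_q$ and the map $v\circ P_q$ on $H$, as well as the form $a(P_q\cdot,P_q\cdot)$ on $V$, are smooth in $q$ in the operator norm.
For $\vp\in V$, we have $\del_j(P_q\vp)=P_qY_j^q\vp$ in $L^2$, where $Y_j\in C^\infty(\cY;\mathrm L(V,H))$.
\end{lem}

\begin{proof}
By cutting off vector potentials, we find $w_\xi\in\cV_{q_0}$, linear in $\xi$, with $v(w_\xi)=\xi$.
For $q=\exp(\xi)q_0$ with small $\xi$, let $\Psi_q$ be the time-one flow of $w_\xi$.
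It preserves volume, and it maps a neighborhood of $\cS_i(q_0)$ rigidly to one of $\cS_i(q)$.
We set $P_q\vp\coloneqq(\nabla\Psi_q\,\vp)\circ\Psi_q^{-1}$.
The smoothness of the forms follows by a change of variables.
Moreover, $Y_j^q\vp=\vp\cdot\nabla y-y\cdot\nabla\vp$ with $y\coloneqq(\nabla\Psi_q)^{-1}\del_j\Psi_q\in\cV_{q_0}$, and this bracket preserves $\cV_{q_0}$.
\end{proof}

We call a field \emph{admissible} if it is a finite sum of fields $P_q\tilde\vp(q)$, in possibly different charts, with $\tilde\vp\in C_c(\cY;V)\cap C^1(\cY;H)$.
Such a field is a limit of test fields, uniformly in $H^1$ and with first $q$-derivatives converging uniformly in $L^2$.
To see this, mollify $\tilde\vp$ in $q$ and use that $\cV_{q_0}$ is dense in $V$.
In particular, Wick products of the variables $u(\vp)$ with admissible $\vp$ lie in $\oP$.
Likewise, test fields are dense in $L^p(m;V_q)$ for $p<\infty$, and $\cP$ is dense in $L^2(\mu)$.

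\begin{lem}\label{lem:Z}
For $q\in\cY$, there are unitary maps $Z_q\colon H\to H_q$ such that
\begin{enumerate}[(a)]
\item $Z_q\colon V\to V_q$ is an isomorphism, and $k(q)Z_q\vp$ is admissible for $k\in C_c^\infty(\cY)$ and $\vp\in V$,
\item $v\circ Z_q$ is bounded on $H$, and it is smooth in $q$ as a map on $V$, and
\item $T_j^q\coloneqq Z_q^{-1}\del_jZ_q$ is bounded from $V$ to $H$, and
\[
|\la(T_j^q-T_j^{q'})\vp,\psi\ra_H|\le C|q-q'|\,\|\vp\|_V\|\psi\|_V .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $A$ be the positive self-adjoint operator of the form $a$ in $H$, and write $g_q=\la\Gamma_q\cdot,\cdot\ra_H$.
The operator of the same form $a$ in $(H,g_q)$ is $A_q\coloneqq\Gamma_q^{-1}A$.
It has the same domain as $A$, and its square root has domain $V$.
Hence
\[
W_q\coloneqq A_q^{1/2}A^{-1/2}
\]
is unitary from $H$ to $(H,g_q)$ and maps $V$ onto $V$.
We set $Z_q\coloneqq P_qW_q$.
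For $\vp\in V$, we have
\begin{equation}\label{eq:W}
\|W_q\vp\|_V^2=\la\Gamma_q^{-1}A^{1/2}\vp,A^{1/2}\vp\ra_H,\qquad W_q\vp=A_q^{-1/2}\Gamma_q^{-1}A^{1/2}\vp=\frac1\pi\int_0^\infty(t\Gamma_q+A)^{-1}A^{1/2}\vp\,\frac{\mathrm dt}{\sqrt t}.
\end{equation}
The operator $(t\Gamma_q+A)^{-1}$ and its $q$-derivatives are $O((1+t)^{-1})$ in $\mathrm L(H)$.
Thus $W\in C^\infty(\cY;\mathrm L(V,H))$.
By the first identity in \eqref{eq:W}, the maps $W_q^{\pm1}$ are bounded on $V$, and $\|W_q\vp\|_V$ is continuous in $q$.
So $q\mapsto W_q\vp$ is continuous in $V$.
This proves (a) and (b).

For (c), put $\beta_q(\vp,\psi)\coloneqq g_q(Y_j^q\vp,\psi)$. Then
\[
\la T_j^q\vp,\psi\ra_H=\beta_q(W_q\vp,W_q\psi)+g_q(\del_jW_q\vp,W_q\psi).
\]
Both terms are bounded on $V\times H$, and the second one is smooth in $q$ on $V\times V$.
The form $\beta_q$ is smooth in $q$ on $V\times H$.
It is also bounded on $H\times V$, because
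\[
\beta_q(\vp,\psi)+\beta_q(\psi,\vp)=\del_jg_q(\vp,\psi)-(\del_j\bI_q)(v(P_q\vp),v(P_q\psi))
\]
is bounded on $H\times H$.
The difference of the first terms at $q$ and $q'$ equals
\[
\beta_q((W_q-W_{q'})\vp,W_q\psi)+\beta_q(W_{q'}\vp,(W_q-W_{q'})\psi)+(\beta_q-\beta_{q'})(W_{q'}\vp,W_{q'}\psi).
\]
Each summand is at most $C|q-q'|\,\|\vp\|_V\|\psi\|_V$.
\end{proof}

\subsection{The mobility matrix and the contact set}
For forces and torques $f\in\R^{6N}$, the steady Stokes flow $\Sigma_qf\in V_q$ is defined by $a(\Sigma_qf,\psi)=f\cdot v(\psi)$ for all $\psi\in V_q$.
The \emph{mobility matrix} is given by $M(q)f\coloneqq v(\Sigma_qf)$, so that
\[
|f|_M^2\coloneqq f\cdot M(q)f=\|\Sigma_qf\|_V^2=\sup_{\psi\in V_q,\ \|\psi\|_V=1}(f\cdot v(\psi))^2 .
\]
It is symmetric and positive definite, and it is bounded by \eqref{eq:poincare}.
By Lemma~\ref{lem:P}, $M$ is smooth, and $\Sigma_q\del k(q)$ is admissible for $k\in C_c^\infty(Q)$.
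The next lemma rests on an inequality of Starovoitov \cite{Sta}, whose short proof we include.

\begin{lem}\label{lem:cutoff}
There are $\chi_l\in C_c^\infty(Q;[0,1])$ with $\int|\del\chi_l|_M^2\rd m\to0$ such that $\chi_l=1$ on any given compact subset of $Q$ for large $l$.
\end{lem}

\begin{proof}
Let $d(q)$ be the smallest distance between two bodies or between a body and $\del\cO$.
This is a Lipschitz function, and we claim that
\begin{equation}\label{eq:gap}
|\del d|_M^2\le Cd\ \text{ a.e.}\qquad\text{and}\qquad m(d\le s)\le Cs .
\end{equation}
It suffices to consider small $d$ and $s$.
Let $r_0$ be a radius for which the bodies satisfy the interior ball condition and $\cO$ satisfies the exterior one.

Let the points $x$ and $y$ realize $d(q)$, and let $n\coloneqq(x-y)/d$.
Choose balls $K_x$ and $K_y$ of radius $r_0$ inside the two solids that are tangent at $x$ and $y$.
Their centers lie on the line through $x$ and $y$.
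Given $\psi\in V_q$, we subtract a rigid field to obtain a divergence-free $w$ that vanishes on $K_y$ and is rigid on $K_x$.
If $d$ is differentiable at $q$, then $\del d\cdot v(\psi)=w(x)\cdot n$, because the distance of the moved points $x$ and $y$ majorizes $d$, with equality at $q$.
Let $\Omega_r$ be the region between the two balls within distance $r$ of the axis.
The flux of $w$ through its cap on $K_x$ is $\pi r^2\,w(x)\cdot n$, and it is balanced by the flux through the lateral surface.
The region $\Omega\coloneqq\Omega_{\sqrt d}$ has height $O(d)$ and volume $O(d^2)$.
We integrate over $0<r<\sqrt d$ and use Poincar\'e's inequality in the direction $n$. This gives
\[
d^{3/2}|w(x)\cdot n|\le C\|w\|_{L^1(\Omega)}\le Cd\|w\|_{L^2(\Omega)}\le Cd^2\|\nabla w\|_{L^2(\Omega)}\le Cd^2\|\psi\|_V,
\]
which is the first claim.

For the second claim, fix the orientation of one body $\cS$, and let $\cS'$ be another body or $\del\cO$.
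The translations of $\cS$ at distance in $(0,s]$ from $\cS'$ lie in the $s$-neighborhood of $K\coloneqq\cS'-\cS$, but not in $K$.
The compact set $K$ is a union of balls of radius $r_0$.
If all radii are multiplied by $\kappa\ge1$, the volume of such a union grows at most by the factor $\kappa^3$.
For finitely many balls, this follows by dilating within each Voronoi cell, and the general case follows by exhaustion.
So these translations have measure $O(s)$, and Fubini's theorem gives \eqref{eq:gap}.

Now let $\chi_l$ equal $0$ for $d\le e^{-2l}$, equal $1$ for $d\ge e^{-l}$, and be affine in $\log d$ in between.
By \eqref{eq:gap}, we have $\int|\del\chi_l|_M^2\rd m\le C/l$.
It remains to mollify.
\end{proof}

\section{Main results}\label{sec:main}

We first say what we mean by a solution.
Testing \eqref{eq:system} with a test field and using \eqref{eq:B} leads to
\begin{equation}\label{eq:weak}
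\mathrm du(\vp)=\Bigl[u(\Delta\vp)+\eps\sum_jv_j(u)\,u(\del_j\vp)-\eps\,\del U\cdot v(\vp)+\eps B(q,u;\vp)\Bigr]\mathrm dt+\mathrm d\mathcal M^\vp .
\end{equation}
Here $\mathcal M^\vp$ is a continuous martingale with quadratic variation $2\int_0^t\|\vp(q_s)\|_V^2\rd s$.
The kinematic equations become $\mathrm dk(q)=\eps\,v(u)\cdot\del k(q)\rd t$.
By It\^o's formula, the Kolmogorov operator is $\cL\coloneqq\cL^+$, where $\cL^\pm\coloneqq\cL_0\pm\eps(\cT+\cB)$ and, for $F$ as in \eqref{eq:cyl},
\begin{align*}
\cL_0F&\coloneqq\sum_i\Phi_i\,u(\Delta\vp_i)+\sum_{i,k}\Phi_{ik}\,a(\vp_i,\vp_k),\qquad\cB F\coloneqq\sum_i\Phi_i\,B(q,u;\vp_i),\\
\cT F&\coloneqq\sum_jv_j(u)\Bigl(\del_j\Phi+\sum_i\Phi_i\,u(\del_j\vp_i)\Bigr)-\del U\cdot v(DF).
\end{align*}

\begin{defn}\label{def:sol}
A progressively measurable $\cX$-valued process $X=(q_t,u_t)_{t\ge0}$ is an \emph{energy solution} of \eqref{eq:system} if, for some constant $C$,
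\begin{enumerate}[(a)]
\item the law of $X_t$ is at most $C\mu$ for all $t\ge0$,
\item $F(X_t)-F(X_0)-\int_0^t\cL F(X_s)\rd s$ is a martingale for all $F\in\cC$, and
\item $\E\bigl|\int_s^th(X_r)\rd r\bigr|\le C(t-s)^{1/2}\|h\|_{-1}$ for all $h\in L^2(\mu)$ and $s<t$.
\end{enumerate}
\end{defn}

Applied to smooth functions of $u(\vp)$, condition (b) shows that $u_t(\vp)$ has a continuous modification that satisfies \eqref{eq:weak}, see \cite[Theorem~II.2.42]{JS}.
Condition (c) carries the no-slip condition, which test fields alone do not detect.
Indeed, let $\vp$ be admissible with $a(\vp(q),\cdot)=\la e(q),\cdot\ra_q$ for some $e\in L^2(m;H_q)$, so that $\vp(q)$ lies in the domain of the no-slip fluid-structure operator.
If test fields $\vp_l$ approximate $\vp$, then $\|u(\Delta\vp_l)+u(e)\|_{-1}\to0$.
Hence \eqref{eq:weak} holds for $\vp$ with $-u(e)$ in place of $u(\Delta\vp)$.

Our first result is the global well-posedness.

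\begin{thm}\label{thm:wp}
Let $\eps>0$ and $\delta\in(0,1]$.
For each probability measure $\nu$ with bounded density with respect to $\mu$, there is an energy solution of \eqref{eq:system} with initial law $\nu$, and its finite-dimensional distributions are unique.
Moreover,
\begin{enumerate}[(a)]
\item the solution is a Markov process, $\mu$ is invariant, and $\mu$ is ergodic if $Q$ is connected;
\item the process $q$ has a continuous modification with values in $Q$. In other words, almost surely, the bodies never touch each other or the wall.
\end{enumerate}
\end{thm}

We denote the law of the stationary solution by $\bP_\mu$.
For any probability measure $\nu\ll\mu$, we set $\bP_\nu\coloneqq\frac{\mathrm d\nu}{\mathrm d\mu}(X_0)\,\bP_\mu$.
For bounded densities, this is the solution from Theorem~\ref{thm:wp}.
The main result is the following.

\begin{thm}\label{thm:limit}
Consider a sequence of parameters with $\eps\to0$, $\delta\in(0,1]$ and $\eps\delta^{-1/2}\to\lambda\in[0,\infty)$, and let $\nu\ll\mu$.
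Then under $\bP_\nu$, the process $(q_{t/\eps^2})_{t\ge0}$ converges in law in $C([0,\infty);\bG)$ to the diffusion on $Q$ with generator
\begin{equation}\label{eq:BD}
\oL k\coloneqq\frac1{\eta(\lambda)}\mdiv_m(M\del k)=\frac1{\eta(\lambda)}\sum_{i,j}\bigl(M_{ij}\del_i\del_jk+\del_iM_{ij}\,\del_jk-M_{ij}\del_iU\,\del_jk\bigr),
\end{equation}
started from the $q$-marginal of $\nu$.
This diffusion has infinite lifetime in $Q$.

The number $\eta(\lambda)$ is given by the Green-Kubo formula \eqref{eq:GK} and depends only on $\lambda$ and $\vartheta$.
It is strictly increasing in $\lambda\ge0$, with $\eta(0)=1$ and
\begin{equation}\label{eq:eta}
\eta(\lambda)\le1+c_\vartheta\lambda^2,\qquad\eta(\lambda)=1+c_\vartheta\lambda^2+O(\lambda^4),\qquad c_\vartheta\coloneqq\frac7{60\pi^2}\int_0^\infty\widehat\vartheta(r)^4\rd r,
\end{equation}
where $\widehat\vartheta(|p|)=\int e^{-ip\cdot x}\vartheta(x)\rd x$.
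\end{thm}

\begin{rem}
\begin{enumerate}[(a)]
\item In the units of \eqref{eq:scaling}, the diffusion matrix is $k_BT$ times the Stokes mobility for the viscosity $\eta_{\mathrm{eff}}=\eta_0\,\eta(\lambda)$.
For a ball of radius $R$ far from the wall and from other bodies, Stokes' formulas give the coefficients $k_BT/(6\pi\eta_{\mathrm{eff}}R)$ for translation and $k_BT/(8\pi\eta_{\mathrm{eff}}R^3)$ for rotation.
\item The middle term in \eqref{eq:BD} is the thermal drift. The limit does not depend on the densities of the bodies, and the initial positions need not be in equilibrium.
\item The case $\lambda=0$ includes the limit $\eps\to0$ with $\delta$ fixed, which is the limit of infinite Schmidt number considered in \cite{DBDGD}.
It is the only case in which the bare viscosity gives the correct answer.
The constant $c_\vartheta$ agrees with the classical one-loop correction \cite{FNS}.
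\end{enumerate}
\end{rem}

\section{The Kolmogorov operator of the fluid-structure system}\label{sec:Kolm}

In this section, $\eps$ and $\delta$ are fixed.
We start with the algebraic structure of $\cL$.

\begin{lem}\label{lem:structure}
On $\cC$, we have $\la\cL_0F,G\ra=-\la F,G\ra_1$ and $\E_q[\cB F]=0$, and $\cT$ and $\cB$ are antisymmetric.
For $F,G\in\cP$,
\begin{align}
\la\cT F,G\ra&=\sum_j\bigl(\la\del_jF,D_jG\ra-\la D_jF,\del_jG\ra\bigr),\label{eq:T}\\
\la\cB F,G\ra&=\int\bigl(b(D^2G;DF)-b(D^2F;DG)\bigr)\rd\mu,\label{eq:Bform}
\end{align}
where $b(\vp\otimes\psi;\cdot)\coloneqq b(\vp,\psi;\cdot)$.
Both operators extend by continuity to maps from $\oP$ to $L^2(\mu)$, and $\cB$ extends to a bounded map from $\cH$ to $L^1(\mu)$.
\end{lem}

\begin{proof}
We compute with $F=k\exp(u(\vp)-\frac12\la\vp,\vp\ra_q)$ and $G=k'\exp(u(\psi)-\frac12\la\psi,\psi\ra_q)$, where $k,k'\in C_c^\infty(Q)$.
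We have $\E_q[FG]=kk'e^{\la\vp,\psi\ra_q}$, and weighting $\gamma_q$ by $FG$ shifts $u$ by $\vp+\psi$.
Hence $\E_q[G\cL_0F]=-a(\vp,\psi)\E_q[FG]$.
The form $b$ is symmetric in its first two arguments, and $b(\vp,\vp;\vp)=0$.
By polarization, $2b(\vp,\psi;\vp)+b(\vp,\vp;\psi)=0$, and so
\[
\E_q[G\cB F]=b(\vp+\psi,\vp+\psi;\vp)\E_q[FG]=\bigl(b(\psi,\psi;\vp)-b(\vp,\vp;\psi)\bigr)\E_q[FG].
\]

For $\cT$, we introduce
\[
c(\vp,\psi;\zeta)\coloneqq\sum_jv_j(\zeta)(\del_j\bI_q)(v(\vp),v(\psi))=\int_{\cS(q)}(\rho_q-1)\,\zeta\cdot\nabla(\vp\cdot\psi)\rd x .
\]
Since $\nabla\vp$ is antisymmetric on the bodies, $c(\vp,\vp;\vp)=0$.
So $c$ satisfies the same polarized identity as $b$.
By definition,
\begin{equation}\label{eq:Texpl}
\cT F=\sum_jv_j(u)\Bigl(\del_jF-\tfrac12\sum_{i,l}(\del_j\bI_q)_{il}D_iD_lF\Bigr)-\sum_j\del_jU\,D_jF .
\end{equation}
Gaussian integration by parts and $D_j\del_j=\del_jD_j$ give
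\[
\E_q[G\cT F]=\sum_j\E_q\bigl[G\,\del_jD_jF+\del_jF\,D_jG-\del_jU\,G\,D_jF\bigr]-\tfrac12c(\vp,\vp;\vp+\psi)\E_q[FG].
\]
Differentiating $\E_q[G\,D_jF]=v_j(\vp)kk'e^{\la\vp,\psi\ra_q}$ gives
\[
\sum_j\del_j\E_q[G\,D_jF]=\sum_j\E_q\bigl[G\,\del_jD_jF+D_jF\,\del_jG\bigr]+c(\vp,\psi;\vp)\E_q[FG].
\]
The terms with $c$ in these two identities are equal.
We subtract the identities and integrate with respect to $m$, which yields \eqref{eq:T} for exponentials.

Expanding in powers of $\vp$ and $\psi$ and polarizing, we get all the formulas on $\cP$.
They also hold for imaginary $\vp$ and $\psi$.
By Fourier inversion and truncation of $\Phi$, this gives the assertions on $\cC$.
In particular, the operators do not depend on the representation \eqref{eq:cyl}.

Formula \eqref{eq:Texpl} holds on $\cP$ and shows that $\|\cT F\|\le C\|F\|_*$, with $C$ depending on the degree and the $q$-support.
Finally, $|\cB F|\le C\beta\|DF\|_V$, where $\beta\coloneqq\|Ju\otimes Ju-\E_q[Ju\otimes Ju]\|_{L^2(\R^3)}$.
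All moments of $\beta$ are bounded uniformly in $q$.
The assertions on $\cB$ now follow from H\"older's inequality and the equivalence of Gaussian moments in bounded degree.
\end{proof}

The key step is the following energy identity for bounded weak solutions.
It assumes no regularity in $q$.

\begin{prop}\label{prop:energy}
Let $f\in\cH\cap L^\infty(\mu)$ and $g\in L^2(\mu)$.
Suppose that, for one of the two signs, $\la f,\cL^\pm F\ra=\la g,F\ra$ for all $F\in\cP$.
Then $\la g,f\ra=-\|f\|_1^2$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:structure}, we have
\begin{equation}\label{eq:weakK}
\la g,F\ra=-\la f,F\ra_1\pm\eps\la f,\cT F\ra\pm\eps\la f,\cB F\ra\quad\text{for all }F\in\oP .
\end{equation}

\emph{Step 1: the operator $\cT$ in a chart.}
Let $\F$ be the Fock space over $H$.
Let $\F^1$ be the subspace on which $|G|^2\coloneqq\|G\|_\F^2+\sum_nn\,n!\,\|G_n\|^2_{V\otimes H^{\otimes(n-1)}}$ is finite.
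The maps $Z_q^{\otimes n}$ from Lemma~\ref{lem:Z} identify functions supported over $\cY$ with maps from $\cY$ to $\F$.
Since $Z_q$ is unitary, the norm of $\cH$ becomes equivalent to that of $L^2(\cY;\F^1)$, with constants independent of the degree.
By Lemma~\ref{lem:Z}(a), each element of $C_c^\infty(\cY;\F^1)$ of bounded degree lies in $\oP$.

Under this identification, $D_j$ becomes the annihilation operator of the functional $v_j\circ Z_q$.
The derivative $\del_j$ becomes $\del_j+\mathsf T_j$, where $\mathsf T_j$ acts on a kernel as the sum of $T_j^q$ over all its variables.
For $F$ of degree $n$ and $G\in\F^1$, Lemma~\ref{lem:Z} and the symmetry of the kernels give
\begin{gather*}
\|D_jF\|_\F+\|(\del_iD_j)F\|_\F\le C|F|,\qquad|D_jF|+\|\mathsf T_jF\|_\F\le Cn^{1/2}|F|,\\
|\la(\mathsf T_j^q-\mathsf T_j^{q'})F,G\ra_\F|\le C|q-q'|\,|F|\,|G| .
\end{gather*}
We write \eqref{eq:T} in coordinates $y$ on $\cY$ and move the derivative from $G$ to $F$. This gives
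\begin{equation}\label{eq:Tchart}
\la\cT F,G\ra=\int_\cY\Bigl[\sum_k\sigma_k^y(\del_{y_k}F,G)+\theta^y(F,G)+r^y(F,G)\Bigr]\mathrm dy .
\end{equation}
Here $\sigma_k$ is a linear combination, with smooth coefficients, of the symmetric forms $\la F,D_jG\ra_\F+\la D_jF,G\ra_\F$.
The form $\theta$ is a smooth multiple of the antisymmetric form $\sum_j(\la\mathsf T_jF,D_jG\ra_\F-\la D_jF,\mathsf T_jG\ra_\F)$.
The remainder $r$ contains the terms where the derivative falls on $D_j$ or on a coefficient.
These forms couple only adjacent degrees.
By the estimates above, $\sigma_k$, $\del_y\sigma_k$ and $r$ are bounded on $\F^1\times\F^1$.
In degrees at most $n+1$, the form $\theta$ and its Lipschitz constant in $y$ are $O(n^{1/2})$.
By continuity, \eqref{eq:Tchart} holds for $F\in C_c^\infty(\cY;\F^1)$ of bounded degree and all $G\in L^2(\cY;\F^1)$.

\emph{Step 2: a commutator estimate.}
Let $\kappa_n$ be an even mollifier in $y$ at scale $1/n$.
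Let $\zeta_n$ multiply the kernel of degree $i$ by $(1-i/n)^+$.
For $G\in L^2(\cY;\F^1)$ supported in a fixed compact set, put
\[
K_nG\coloneqq\zeta_n(\kappa_n*G)\in\oP\quad\text{and}\quad\Lambda_n(G)\coloneqq\la\cT K_nG,G\ra .
\]
Then $K_nG\to G$ in $L^2(\cY;\F^1)$, and we claim that $\Lambda_n(G)\to0$.
We write $\Lambda_n(G)$ as a double integral, with $G=G(y)$ and $G'=G(y')$, and we symmetrize in $y$ and $y'$.
Since $\del_k\kappa_n$ is odd and $\sigma_k$ is symmetric, the terms with $\sigma_k$ give the integrand
\[
\tfrac12\del_k\kappa_n(y-y')\Bigl[(\sigma_k^y-\sigma_k^{y'})(\zeta_nG',G)+\sigma_k^{y'}(\zeta_nG',G)-\sigma_k^{y'}(G',\zeta_nG)\Bigr].
\]
The values of $\zeta_n$ in adjacent degrees differ by at most $1/n$.
So the bracket is at most $Cn^{-1}|G||G'|$, while $\|\del_k\kappa_n\|_{L^1}\le Cn$.
Since $\kappa_n$ is even and $\theta$ is antisymmetric, the term with $\theta$ gives
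\[
\tfrac12\kappa_n(y-y')\Bigl[(\theta^y-\theta^{y'})(\zeta_nG',G)+\theta^{y'}(\zeta_nG',G)-\theta^{y'}(G',\zeta_nG)\Bigr].
\]
This bracket is at most $Cn^{-1/2}|G||G'|$.
As $r$ is bounded, we conclude that $|\Lambda_n(G)|\le C\|G\|^2_{L^2(\cY;\F^1)}$ uniformly in $n$.
By polarization, the quadratic forms $\Lambda_n$ are equicontinuous.
For smooth $G$ of bounded degree, $\Lambda_n(G)\to\la\cT G,G\ra=0$.
Such $G$ are dense, so the claim follows.

\emph{Step 3: conclusion.}
Let $\chi\in C_c^\infty(\cY)$, and insert $F^n\coloneqq\chi K_n(\chi f)$ into \eqref{eq:weakK}.
We have $F^n\to\chi^2f$ in $\cH$.
Since $f$ is bounded, $f^2\in\cH$, and
\[
\la f,\cB F^n\ra\to\int f\,\cB(\chi^2f)\rd\mu=\tfrac12\int\cB(\chi^2f^2)\rd\mu=0 .
\]
By the Leibniz rule, Step 2 and Gaussian integration by parts,
\[
\la f,\cT F^n\ra=\Lambda_n(\chi f)+\la f\,v(u)\cdot\del\chi,K_n(\chi f)\ra\to\int f^2\chi\,v(u)\cdot\del\chi\rd\mu=\int f\,v(Df)\cdot\del(\chi^2)\rd\mu .
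\]
Therefore,
\[
\la g,\chi^2f\ra=-\int\chi^2\|Df\|_V^2\rd\mu\pm\eps\int f\,v(Df)\cdot\del(\chi^2)\rd\mu .
\]
This identity is linear in $\chi^2$.
By a partition of unity into squares, it holds for all $\chi\in C_c^\infty(Q)$.
For $\chi=\chi_l$ from Lemma~\ref{lem:cutoff}, the last integral is at most $2\|f\|_\infty\|f\|_1(\int|\del\chi_l|_M^2\rd m)^{1/2}$ in absolute value.
Letting $l\to\infty$ finishes the proof.
\end{proof}

We can now construct the semigroup.
As in Stannat's work \cite{Stan}, the starting point is the dissipativity of diffusion operators in $L^1$.

\begin{thm}\label{thm:semigroup}
There is a strongly continuous semigroup $(\mathsf P_t)$ of Markov contractions on $L^2(\mu)$ that leaves $\mu$ invariant and whose generator extends $(\cL,\cC)$.
For its resolvent $\cR_\alpha$, $\alpha>0$, and $g\in L^2(\mu)$, the function $f=\cR_\alpha g$ lies in $\cH$ and satisfies
\begin{equation}\label{eq:res}
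\la f,(\alpha-\cL^-)F\ra=\la g,F\ra\ \text{ for all }F\in\cC,\qquad\alpha\|f\|^2+\|f\|_1^2=\la g,f\ra .
\end{equation}
In particular, the adjoint generator extends $(\cL^-,\cC)$.
\end{thm}

\begin{proof}
On $L^1(\mu)$, consider the seminorm
\[
\mathcal N(h)\coloneqq\inf\{\|h_1\|_{L^1}+\alpha^{1/2}\|h_2\|_{-1}:h=h_1+h_2,\ h_2\in L^2(\mu)\}.
\]
We claim that $\alpha\|F\|_{L^1}\le\mathcal N((\alpha-\cL^-)F)$ for $F\in\cC$.
For $c>0$, let $\Theta(s)\coloneqq s(s^2+c^2)^{-1/2}$.
Then $|\Theta|\le1$, $0\le\Theta'\le1/c$ and $s\Theta(s)\ge|s|-c$.
The operator $\cT+\cB$ obeys the chain rule and has mean zero on $\cC$, so $\la(\cT+\cB)F,\Theta(F)\ra=0$.
If $(\alpha-\cL^-)F=h_1+h_2$, testing with $\Theta(F)$ therefore gives
\[
\alpha\|F\|_{L^1}-\alpha c+c\|\Theta(F)\|_1^2\le\|h_1\|_{L^1}+\|h_2\|_{-1}\|\Theta(F)\|_1 .
\]
Hence $\alpha\|F\|_{L^1}\le\|h_1\|_{L^1}+\alpha c+\|h_2\|_{-1}^2/(4c)$.
Optimizing over $c$ proves the claim.

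Let $g$ be bounded.
By the claim, the functional $(\alpha-\cL^-)F\mapsto\la g,F\ra$ is well defined and bounded by $\alpha^{-1}\|g\|_\infty\mathcal N$.
The Hahn-Banach theorem extends it to $L^1(\mu)$ with the same bound.
The extension is given by a function $f$ with $\alpha\|f\|_\infty\le\|g\|_\infty$, and $f\in\cH$ by \eqref{eq:crit}.
So $f$ satisfies the first identity in \eqref{eq:res}.
By Proposition~\ref{prop:energy}, it satisfies the second one, and it is the only solution in $\cH\cap L^\infty(\mu)$.
We set $\cR_\alpha g\coloneqq f$.
Uniqueness gives linearity and the resolvent identity.
By the second identity in \eqref{eq:res}, $\alpha\cR_\alpha$ extends to a contraction on $L^2(\mu)$, and \eqref{eq:res} persists.
Moreover, $\alpha\cR_\alpha1=1$.
Together with the $L^\infty$-bound, this shows that $\cR_\alpha$ preserves positivity.

Let $F\in\cC$ be bounded, and let bounded functions $g_k$ converge to $(\alpha-\cL)F$ in $L^2(\mu)$.
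Proposition~\ref{prop:energy}, applied to $\cR_\alpha g_k-F$, shows that $\alpha\|\cR_\alpha g_k-F\|\le\|g_k-(\alpha-\cL)F\|$.
Thus $\cR_\alpha(\alpha-\cL)F=F$.
For general $F\in\cC$, the same follows by approximation with $k\arctan(F/k)$.
In particular, $\cR_\alpha$ has dense range, and the Hille-Yosida theorem gives the semigroup.
Finally, a contraction of a Hilbert space has the same fixed points as its adjoint.
So $\mathsf P_t^*1=1$, which is the invariance of $\mu$.
\end{proof}

\section{Effective viscosity and local correctors}\label{sec:visc}

We first define the viscosity of the fluid in $\R^3$.
We then transplant the associated correctors into the moving domain.

\subsection{The Green-Kubo formula}
For sequences $f=(f_n)_{n\ge1}$ and $g=(g_n)_{n\ge1}$ of symmetric tensor fields on $(\R^3)^n$, we set
\begin{gather*}
(f,g)\coloneqq\sum_nn!\int f_n\cdot g_n,\qquad(f,g)_1\coloneqq\sum_nn!\int\nabla f_n\cdot\nabla g_n=\sum_nn\,n!\int\nabla_{x_1}f_n\cdot\nabla_{x_1}g_n,\\
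\frb^\delta(f,g)\coloneqq\sum_nn\,(n+1)!\int b\bigl(g_{n+1}(\cdot,\cdot,y);f_n(\cdot,y)\bigr)\rd y,
\end{gather*}
and $|f|_1^2\coloneqq(f,f)_1$.
Note that $b(\Psi;\vp)=\int(J\otimes J\,\Psi)(x,x):\D J\vp(x)\rd x$.
In three dimensions, $\int\widehat\vartheta(\delta|p|)^2|p|^{-2}\rd p=C\delta^{-1}$.
By the Cauchy-Schwarz inequality in Fourier variables, the function $x\mapsto(J\otimes J\,\Psi)(x,x)$ thus has $L^2$-norm at most $C\delta^{-1/2}\|\nabla_{x_1}\Psi\|_{L^2(\R^6)}$.
This gives the graded sector condition, as in \cite{CGT,KRYZ}:
\begin{equation}\label{eq:sector}
|\frb^\delta(f_n,g_{n+1})|\le C\delta^{-1/2}n^{1/2}|f_n|_1|g_{n+1}|_1 .
\end{equation}
We write $\frb$ for $\frb^\delta$ with $\delta=1$.

A \emph{local kernel} is a finite sequence $(f_n)_{n\ge2}$ with $f_n\in C_c^\infty$.
It is \emph{solenoidal} if each $f_n$ is a finite sum of symmetrized tensor products of divergence-free fields in $C_c^\infty(\R^3)^3$.
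Let $\tau_x$ translate all variables by $x$.
For $w\in L^2(\R^3)$, put $w*f\coloneqq\int w(x)\tau_xf\rd x$ and $w^\delta\coloneqq\delta^{3/2}w(\delta\,\cdot)$.
Let $\mathsf Q$ be one of the forms $(\cdot,\cdot)$, $(\cdot,\cdot)_1$ and $\frb$.
For local kernels, $x\mapsto\mathsf Q(\tau_xf,g)$ is continuous with compact support, and we call its integral $\mathsf Q^{\mathrm{av}}(f,g)$.
Then
\begin{equation}\label{eq:av}
\mathsf Q(w^\delta*f,w^\delta*g)=\iint\mathsf Q(\tau_xf,g)\,w(z+\delta x)\,w(z)\rd z\rd x\longrightarrow\|w\|_{L^2}^2\,\mathsf Q^{\mathrm{av}}(f,g)\quad\text{as }\delta\to0 .
\end{equation}
The left-hand side is at most $C(f,g)\|w\|_{L^2}^2$ for all $\delta$.

Let $\cK=\bigoplus_{n\ge2}\cK_n$ be the Hilbert space obtained by completing the solenoidal local kernels with respect to
\[
(f,g)_\cK\coloneqq(f,g)_1^{\mathrm{av}}=\sum_nn!\int_{p_1+\dots+p_n=0}|p|^2\,\widehat f_n\cdot\overline{\widehat g_n}\rd p,\qquad\mathrm dp\coloneqq\prod_{i<n}\frac{\mathrm dp_i}{(2\pi)^3}.
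\]
Let $\Pi(p)$ be the tensor product of the orthogonal projections onto $p_1^\perp,\dots,p_n^\perp$.
Then $\cK_n$ consists of all symmetric functions $z$ of finite norm on this hyperplane with $\Pi z=z$ and $z(-p)=\overline{z(p)}$.
Indeed, suppose that such a $z$ is orthogonal to all tensor products of curls of test functions.
Then $|p|^2\bigl((p_1\times)\otimes\dots\otimes(p_n\times)\bigr)z\rd p$ vanishes as a tempered distribution, and so $z=0$.

For a local kernel $r$, not necessarily solenoidal, we set
\[
\omega_r(k)\coloneqq\sum_nn!\int_{p_1+\dots+p_n=k}\frac{|\Pi(p)\widehat r_n(p)|^2}{|p|^2}\rd p .
\]
This function is bounded and continuous by dominated convergence, since $|p_1|^{-2}$ is locally integrable in $\R^3$.
By the description of $\cK_n$, the functional $(r,\cdot)^{\mathrm{av}}$ has norm $\omega_r(0)^{1/2}$ on $\cK$.
If $g$ is divergence-free in each variable, Plancherel's theorem gives
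\begin{equation}\label{eq:dual}
|(w^\delta*r,g)|^2\le|g|_1^2\int|\widehat w(k)|^2\,\omega_r(\delta k)\frac{\mathrm dk}{(2\pi)^3}.
\end{equation}
The last integral tends to $\|w\|_{L^2}^2\,\omega_r(0)$ as $\delta\to0$.

By \eqref{eq:sector} and \eqref{eq:av}, the formula $(\frB f,g)_\cK\coloneqq\frb^{\mathrm{av}}(f,g)-\frb^{\mathrm{av}}(g,f)$ defines an antisymmetric operator on the elements of $\cK$ of bounded degree.
It maps $\cK_n$ into $\cK_{n-1}\oplus\cK_{n+1}$, where $\cK_1\coloneqq0$, with norm at most $Cn^{1/2}$.
The next argument goes back to \cite{SVY,HTV}.

\begin{lem}\label{lem:skew}
For each $\lambda\in\R$, the image of the solenoidal local kernels under $1-\lambda\frB$ is dense in $\cK$.
In particular, the closure of $\frB$, denoted by the same letter, is skew-adjoint.
\end{lem}

\begin{proof}
Let $z$ be orthogonal to this image.
Then $z$ is orthogonal to $(1-\lambda\frB)z_{\le n}$, where $z_{\le n}$ is the part of $z$ of degree at most $n$.
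By antisymmetry,
\[
\|z_{\le n}\|_\cK^2=\lambda(\frB z_n,z_{n+1})_\cK\le C|\lambda|n^{1/2}\|z_n\|_\cK\|z_{n+1}\|_\cK .
\]
Since $\sum_n\|z_n\|_\cK\|z_{n+1}\|_\cK<\infty$, the right-hand side tends to zero along a subsequence. Thus $z=0$.
\end{proof}

For a symmetric trace-free matrix $E$, the corresponding component of the convective stress has the local kernel
\[
\sigma_E(x_1,x_2)\coloneqq E\int\vartheta(z)\vartheta(x_1-z)\vartheta(x_2-z)\rd z .
\]
More precisely, let $E_1,\dots,E_5$ be an orthonormal basis of these matrices. For divergence-free $\psi\in H^1(\R^3)^3$, viewed as a kernel of degree one, we have
\begin{equation}\label{eq:stress}
\frb(\psi,g)=\sum_i\bigl((E_i:\D\psi)*\sigma_{E_i},g\bigr).
\end{equation}
Let $s_E\in\cK_2$ represent the functional $(\sigma_E,\cdot)^{\mathrm{av}}$.
Since $\vartheta$ is radial, the bilinear form $(s_{E'},(1-\lambda\frB)^{-1}s_E)_\cK$ in $E$ and $E'$ is invariant under rotations.
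By Schur's lemma, it is a multiple of $E:E'$.
We define $\eta(\lambda)$ by
\begin{equation}\label{eq:GK}
2(\eta(\lambda)-1)\,E:E'=\lambda^2\bigl(s_{E'},(1-\lambda\frB)^{-1}s_E\bigr)_\cK .
\end{equation}
This is the resolvent form of the Green-Kubo formula, which expresses the viscosity through the space-time integral of the stress correlation.

By the spectral theorem, $\eta(\lambda)=1+\frac12\int\lambda^2(1+\lambda^2y^2)^{-1}\pi(\mathrm dy)$, where $\pi$ is the spectral measure of $s_{E_1}$ for $i\frB$.
It has a finite second moment, because $s_{E_1}$ lies in the domain of $\frB$.
We have $\widehat\sigma_E(p,-p)=\widehat\vartheta(|p|)^2E$.
Moreover, $|\Pi(e,-e)E|^2=|E|^2-2|Ee|^2+(e\cdot Ee)^2$ has mean $\frac7{15}|E|^2$ over unit vectors $e$.
So the total mass of $\pi$ is
\[
\omega_{\sigma_{E_1}}(0)=\frac7{15}\int_{\R^3}\frac{\widehat\vartheta(|p|)^4}{|p|^2}\frac{\mathrm dp}{(2\pi)^3}=2c_\vartheta>0 .
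\]
Hence $\eta$ is even, strictly increasing on $[0,\infty)$, and satisfies \eqref{eq:eta}.

\subsection{Correctors in the moving domain}
The next result is the fluctuation-dissipation relation in the presence of the bodies.

\begin{prop}\label{prop:corr}
Let $(\eps,\delta)$ be as in Theorem~\ref{thm:limit}, let $\vp$ be a test field, and let $\kappa>0$.
For small $\eps$, there are $F^\pm\in\oP$, depending on $\eps$, with kernels $F_0^\pm=0$ and $F_1^\pm=\vp$, such that $\|F^\pm\|+\|\cT F^\pm\|$ stays bounded and
\[
\limsup_{\eps\to0}\ \sup_{G\in\cH,\ \|G\|_1\le1}\Bigl|\la F^\pm,G\ra_1\mp\eps\la\cB F^\pm,G\ra-\eta(\lambda)\int a(\vp,G_1)\rd m\Bigr|\le\kappa .
\]
\end{prop}

\begin{proof}
Let $\rho_*\le1$ be a positive lower bound for the densities.
For $G\in\cH$ and a.e.\ $q$, the kernels $G_n(q)$ are divergence-free in each variable.
With $e_G(q)^2\coloneqq\E_q\|DG\|_V^2$, they satisfy
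\begin{equation}\label{eq:compare}
|G_{\le n+1}(q)|_1\le\rho_*^{-n/2}e_G(q).
\end{equation}
Suppose that the kernels of $F\in\oP$ of degree $n\ge2$ are supported in $\cF(q)^n$.
Since $\rho_q=1$ in the fluid, the chaos expansion of \eqref{eq:Bform} gives
\begin{equation}\label{eq:transfer}
\la F,G\ra_1=\int(F(q),G(q))_1\rd m,\qquad\la\cB F,G\ra=\int\bigl[\frb^\delta(F(q),G(q))-\frb^\delta(G(q),F(q))\bigr]\rd m .
\end{equation}
The second formula extends from polynomials to all $G\in\cH$ by \eqref{eq:sector} and \eqref{eq:compare}, as only finitely many degrees are involved.
If $\lambda=0$, these estimates show that $F^\pm=u(\vp)$ has the required properties.
So let $\lambda>0$, which forces $\delta\to0$.
We construct $F^+$. For $F^-$, replace $\lambda$ by $-\lambda$ and use that $\eta$ is even.
It suffices to obtain the bound $C\kappa$ with $C$ independent of $\kappa$.

\emph{Step 1: construction.}
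By Lemma~\ref{lem:skew}, there are solenoidal local kernels $c_1,\dots,c_5$, of degree at most $n_0$, with $\|(1-\lambda\frB)c_i-\lambda s_{E_i}\|_\cK<\kappa$.
Since $(1-\lambda\frB)^{-1}$ is a contraction, \eqref{eq:GK} gives
\begin{equation}\label{eq:approxGK}
\lambda(\sigma_{E_k},c_i)^{\mathrm{av}}=2(\eta(\lambda)-1)\,E_i:E_k+O(\kappa).
\end{equation}
The constant in \eqref{eq:compare} depends on $n_0$ and hence on $\kappa$.
For this reason, we approximate the residual once more.
We choose solenoidal local kernels $z_i$ of degree at most $n_0+1$ with
\[
\|z_i\|_\cK<\kappa\quad\text{and}\quad\|(1-\lambda\frB)c_i-\lambda s_{E_i}-z_i\|_\cK\le\kappa\rho_*^{n_0/2}.
\]
As $\vartheta$ has compact support, there is a local kernel $r_i$ of degree at most $n_0+1$ such that
\begin{equation}\label{eq:residual}
(c_i,g)_1-\lambda\bigl[\frb(c_i,g)-\frb(g,c_i)\bigr]-\lambda(\sigma_{E_i},g)=(z_i,g)_1+(r_i,g)\quad\text{whenever }g_1=0 .
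\end{equation}
By the choice of $z_i$, we have $\omega_{r_i}(0)^{1/2}\le\kappa\rho_*^{n_0/2}$.

The scaling $(S_\delta f)_n\coloneqq\delta^{1-3n/2}f_n(\cdot/\delta)$ preserves $(\cdot,\cdot)_1$ and multiplies $L^2$-norms by $\delta$.
It also satisfies $\delta^{1/2}\frb^\delta(S_\delta f,S_\delta g)=\frb(f,g)$.
We put
\[
w_i\coloneqq E_i:\D\vp(q),\qquad c\coloneqq\sum_iw_i^\delta*c_i,\qquad F^+(q)\coloneqq\vp(q)+S_\delta c .
\]
In each variable, $S_\delta c$ is supported within distance $O(\delta)$ of $\supp\D\vp(q)$.
For small $\delta$, this set lies in $\cF(q)$, at a distance from $\del\cF(q)$ that is bounded below uniformly in $q$.
The Riemann sums of the integrals $w_i^\delta*c_i$ thus yield elements of $\cP$, and these converge to $F^+$ in $\|\cdot\|_*$.
So $F^+\in\oP$, and \eqref{eq:transfer} applies.
The derivatives $\del_j$ act only on $\vp$ and $w_i$.
By the bound after \eqref{eq:av}, $\|F^+\|_*$ stays bounded, and hence so does $\|\cT F^+\|$.
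By \eqref{eq:sector} and \eqref{eq:compare}, we may replace $\eps$ by $\lambda\delta^{1/2}$ in the assertion, at the cost of an error $o(1)$.

\emph{Step 2: the error.}
Fix $q$, and let $\vp^\delta\coloneqq S_\delta^{-1}\vp(q)$, so that $E_i:\D\vp^\delta=w_i^\delta$.
Write $S_\delta^{-1}G_{\le n_0+1}(q)=g_1+g$, where $g$ has degrees at least two; the kernel of degree zero plays no role.
By \eqref{eq:transfer}, we have to estimate the sum of
\begin{align*}
\mathrm I&\coloneqq(c,g)_1-\lambda\bigl[\frb(c,g)-\frb(g,c)\bigr]-\lambda\frb(\vp^\delta,g)\quad\text{and}\\
\mathrm{II}&\coloneqq\lambda\frb(g_1,c)-(\eta(\lambda)-1)\,a(\vp^\delta,g_1).
\end{align*}
By \eqref{eq:stress}, \eqref{eq:residual} and translation invariance,
\[
\mathrm I=\sum_i(w_i^\delta*z_i,g)_1+\sum_i(w_i^\delta*r_i,g).
\]
The kernel $S_\delta(w_i^\delta*z_i)$ is divergence-free in each variable and supported in the fluid.
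So the Cauchy-Schwarz inequality for the form $\E_q[a(D\,\cdot,D\,\cdot)]$ bounds $(w_i^\delta*z_i,g)_1$ by $|w_i^\delta*z_i|_1\,e_G(q)$, without any power of $\rho_*$.
By \eqref{eq:av}, $|w_i^\delta*z_i|_1\to\|w_i\|_{L^2}\|z_i\|_\cK$.
For the terms with $r_i$, we use \eqref{eq:dual} and \eqref{eq:compare}.
Altogether,
\[
|\mathrm I|\le(C\kappa+o(1))\,\|\vp(q)\|_V\,e_G(q).
\]
Next, put $K_{ik}(x)\coloneqq(\tau_x\sigma_{E_k},c_i)$. By \eqref{eq:stress},
\[
\frb(g_1,c)=\sum_{i,k}\int(E_k:\D g_1)\,(K_{ik}*w_i^\delta)\rd x .
\]
As $\delta\to0$, we have $\|K_{ik}*w_i^\delta-(\sigma_{E_k},c_i)^{\mathrm{av}}w_i^\delta\|_{L^2}\to0$.
Since $a(\vp^\delta,g_1)=2\sum_i\int w_i^\delta\,(E_i:\D g_1)\rd x$, relation \eqref{eq:approxGK} shows that $\mathrm{II}$ satisfies the same bound as $\mathrm I$.
The terms $o(1)$ do not depend on $G$, and they are bounded uniformly in $q$ and $\delta$.
We integrate over $q$ and conclude by the Cauchy-Schwarz inequality and dominated convergence.
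\end{proof}

\section{Proof of the main results}\label{sec:proofs}

We first build the process from the semigroup of Theorem~\ref{thm:semigroup}.
Along the way, we obtain a moment bound that is uniform in $\eps$ and $\delta$.

\begin{proof}[Proof of Theorem~\ref{thm:wp}]
\emph{Step 1: existence.}
Since $\cX$ is Polish, Kolmogorov's extension theorem gives a stationary Markov process $X$ with semigroup $(\mathsf P_t)$ and marginal $\mu$.
It is continuous in probability, so it has a progressively measurable modification.
Condition (b) of Definition~\ref{def:sol} is Dynkin's formula.
For (c), let $\alpha\coloneqq1/t$ and $f\coloneqq\cR_\alpha h$.
By \eqref{eq:res}, we have $\alpha\|f\|^2+\|f\|_1^2\le\|h\|_{-1}^2$, and the Dynkin martingale $\mathcal M$ of $f$ satisfies $\E\mathcal M_t^2=2t\la h-\alpha f,f\ra=2t\|f\|_1^2$.
From $\int_0^th(X_s)\rd s=\alpha\int_0^tf(X_s)\rd s+f(X_0)-f(X_t)+\mathcal M_t$, we get
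\begin{equation}\label{eq:KV}
\Bigl\|\int_0^th(X_s)\rd s\Bigr\|_{L^2(\bP_\mu)}\le5t^{1/2}\|h\|_{-1}.
\end{equation}
So $X$ is an energy solution under $\bP_\mu$, and hence under $\bP_\nu$ if $\nu$ has a bounded density.

\emph{Step 2: uniqueness.}
Let $X$ be any energy solution, let $s\ge0$, and let $Y$ be a bounded random variable that is measurable at time $s$.
By (a), we have $\E[Yh(X_{s+t})]=\la\varrho_t,h\ra$ for all $h\in L^2(\mu)$, with uniformly bounded functions $\varrho_t$.
By (b), the map $t\mapsto\varrho_t$ is weakly continuous, and the bounded function $f\coloneqq\int_0^\infty e^{-\alpha t}\varrho_t\rd t$ satisfies $\la f,(\alpha-\cL)F\ra=\la\varrho_0,F\ra$ for $F\in\cC$.
Moreover, by (c),
\[
|\la f,h\ra|=\alpha\Bigl|\int_0^\infty e^{-\alpha t}\,\E\Bigl[Y\int_s^{s+t}h(X_r)\rd r\Bigr]\mathrm dt\Bigr|\le C\|h\|_{-1}.
\]
So $f\in\cH$ by \eqref{eq:crit}.
By Proposition~\ref{prop:energy}, $f$ is determined by $\varrho_0$.
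This holds for all $\alpha>0$, so $\varrho_t$ is determined by $\varrho_0$.
Induction on the number of times gives the uniqueness of the finite-dimensional distributions.

\emph{Step 3: ergodicity.}
Taking $G\in C_c^\infty(Q)$ in \eqref{eq:T}, we see that
\begin{equation}\label{eq:meanT}
\E_q[\cT F]=\mdiv_mv(F_1)\quad\text{for }F\in\oP .
\end{equation}
If $f$ is invariant under $(\mathsf P_t)$, then $f=\cR_1f$.
By \eqref{eq:res}, $\|f\|_1=0$, so $f$ depends on $q$ only.
Testing with $F=u(\vp)$ gives $\int f\mdiv_mv(\vp)\rd m=0$.
Every element of $C_c^\infty(Q;\R^{6N})$ is of the form $v(\vp)$ for a test field $\vp$.
Hence $f$ is locally constant, which proves (a).

\emph{Step 4: a maximal inequality.}
We use the forward-backward decomposition of Lyons and Zheng \cite{LZ}.
Let $F=u(\vp)$ with a test field $\vp$.
Under $\bP_\mu$, the reversed process $(X_{\tau-t})_{t\le\tau}$ solves the martingale problem for $\cL^-$.
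Adding the forward and backward Dynkin formulas gives
\[
2\int_0^t\cL_0F(X_s)\rd s=-\mathcal M_t-(\widehat{\mathcal M}_\tau-\widehat{\mathcal M}_{\tau-t}).
\]
Both martingales are continuous, and their quadratic variations grow at the rate $2\|\vp(q)\|_V^2$.
For $p\in\{2,4\}$, the Burkholder-Davis-Gundy inequality thus bounds the $L^p(\bP_\mu)$-norm of the supremum over $t\le\tau$ by $C\tau^{1/2}\|\vp\|_{L^p(m;V_q)}$.

Now let $k\in C^\infty(\bG)$, so that $\cT k=v(u)\cdot\del k$.
We have $\la\cT k,G\ra=\int a(\Sigma_q\del k,DG)\rd\mu$ for $G\in\cC$.
Choose test fields $\vp_l\to\Sigma_q\del k$ in $L^4(m;V_q)$.
Then $\|\cT k+\cL_0u(\vp_l)\|_{-1}\to0$.
By \eqref{eq:KV} at rational times and Fatou's lemma,
\begin{equation}\label{eq:max}
\Bigl\|\sup_{t\le\tau}\Bigl|\int_0^t\cT k(X_s)\rd s\Bigr|\Bigr\|_{L^p(\bP_\mu)}\le C\tau^{1/2}\bigl\||\del k|_M\bigr\|_{L^p(m)},\qquad p\in\{2,4\},
\end{equation}
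with an absolute constant $C$.

\emph{Step 5: absence of collisions.}
For $k\in C_c^\infty(Q)$, we have $\|k\|_1=0$, so the Dynkin martingale of $k$ vanishes. This means that
\begin{equation}\label{eq:kin}
k(q_t)-k(q_0)=\eps\int_0^t\cT k(X_s)\rd s\quad\text{a.s.}
\end{equation}
For $k\in C^\infty(\bG)$, we apply this to $\chi_lk$.
Since $\int|\del(k-\chi_lk)|_M^2\rd m\to0$, estimate \eqref{eq:max} shows that \eqref{eq:kin} holds for $k$ as well.
Taking for $k$ the matrix entries of $q$, we obtain a continuous modification of $q$ with values in $\overline Q$.
As $\chi_l$ vanishes on $\del Q$, it follows from \eqref{eq:max} and \eqref{eq:kin} that
\[
\bP_\mu(q_t\in\del Q\text{ for some }t\le\tau)\le m(\chi_l<1)+C\eps^2\tau\int|\del\chi_l|_M^2\rd m .
\]
The right-hand side tends to zero by Lemma~\ref{lem:cutoff}, which proves (b).
\end{proof}

We turn to the limit theorem.
The main point is the strong convergence of the resolvents.

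\begin{proof}[Proof of Theorem~\ref{thm:limit}]
The properties of $\eta\coloneqq\eta(\lambda)$ were proved after \eqref{eq:GK}.

\emph{Step 1: the limit equation.}
Let $\alpha>0$ and $g\in L^\infty(m)$.
Suppose that a bounded function $f$ solves $\alpha f-\oL f=g$ in the sense of distributions on $Q$.
Then $f\in H^2_{\mathrm{loc}}$ by elliptic regularity, and testing with $\chi_l^2f$ gives
\[
\alpha\|\chi_lf\|^2+\frac1\eta\int|\del(\chi_lf)|_M^2\rd m=\la g,\chi_l^2f\ra+\frac1\eta\int f^2|\del\chi_l|_M^2\rd m .
\]
By Lemma~\ref{lem:cutoff}, the limit $l\to\infty$ yields
\begin{equation}\label{eq:limenergy}
\alpha\|f\|^2+\frac1\eta\int|\del f|_M^2\rd m=\la g,f\ra .
\end{equation}
In particular, bounded solutions are unique.
The diffusion generated by $\oL$ and killed on leaving $Q$ has a symmetric, strongly continuous semigroup $(\overline{\mathsf P}_t)$ on $L^2(m)$.
Its resolvent $\overline\cR_\alpha g$ is a bounded solution, and hence the only one.
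For $g=1$, we obtain $\alpha\overline\cR_\alpha1=1$, so the lifetime is infinite.

\emph{Step 2: weak convergence of the resolvents.}
Let $f^\eps\coloneqq\eps^2\cR_{\alpha\eps^2}g$ be the resolvent of the accelerated process.
We write $f^\eps=\bar f^\eps+\eps h^\eps$ with $\bar f^\eps\coloneqq\E_q[f^\eps]$.
By Theorem~\ref{thm:semigroup},
\begin{equation}\label{eq:epsenergy}
\alpha\|f^\eps\|_\infty\le\|g\|_\infty\quad\text{and}\quad\alpha\|f^\eps\|^2+\|h^\eps\|_1^2=\la g,f^\eps\ra .
\end{equation}
Since $\E_q[h^\eps]=0$, estimate \eqref{eq:poincare} gives $\|h^\eps\|\le C\|h^\eps\|_1\le C$.
Along a subsequence, $f^\eps$ and $\bar f^\eps$ converge weakly in $L^2(\mu)$ to a bounded function $f$ of $q$.
We may also assume that the kernels $h_1^\eps$ of degree one converge weakly in $L^2(m;V_q)$ to some $\psi$.
For $F\in\oP$, the first identity in \eqref{eq:res}, together with \eqref{eq:meanT} and $\E_q[\cB F]=0$, reads
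\begin{equation}\label{eq:epsweak}
\la h^\eps,F\ra_1+\eps\la h^\eps,\cB F\ra+\int\bar f^\eps\mdiv_mv(F_1)\rd m=\eps\la g-\alpha f^\eps,F\ra-\eps\la h^\eps,\cT F\ra .
\end{equation}
For $F=k\in C_c^\infty(Q)$, the left-hand side vanishes.
We divide by $\eps$ and pass to the limit, which gives
\begin{equation}\label{eq:lim1}
\alpha\la f,k\ra+\int v(\psi)\cdot\del k\rd m=\la g,k\ra .
\end{equation}
Next, we insert $F=F^-$ from Proposition~\ref{prop:corr}.
The right-hand side of \eqref{eq:epsweak} is then $O(\eps)$.
Letting first $\eps\to0$ and then $\kappa\to0$, we obtain
\begin{equation}\label{eq:lim2}
\eta\int a(\psi,\vp)\rd m=-\int f\mdiv_mv(\vp)\rd m
\end{equation}
for all test fields $\vp$.
By approximation, this holds for all admissible fields.
For $\vp=\Sigma_q\del k$, it says that $\int v(\psi)\cdot\del k\rd m=-\la f,\oL k\ra$.
So \eqref{eq:lim1} and Step 1 show that $f=\overline\cR_\alpha g$.
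Integrating by parts in \eqref{eq:lim2}, we also find that $\eta\psi=\Sigma_q\del f$.

\emph{Step 3: strong convergence of the resolvents.}
We now use the other corrector $F^+$.
By \eqref{eq:epsweak} and \eqref{eq:lim2},
\[
\la h^\eps,F^+\ra_1+\eps\la h^\eps,\cB F^+\ra\to\eta\int a(\psi,\vp)\rd m .
\]
By Proposition~\ref{prop:corr}, the same expression with a minus sign has the same limit, up to $O(\kappa)$.
Adding the two relations, we see that this is also true of $\la h^\eps,F^+\ra_1$.
Since $\la\cB F^+,F^+\ra=0$, the same proposition applied to a multiple of $G=F^+$ gives $\|F^+\|_1^2=\eta\int a(\vp,\vp)\rd m+O(\kappa)+o(1)$.
From $\|h^\eps\|_1^2\ge2\la h^\eps,F^+\ra_1-\|F^+\|_1^2$, and after letting $\kappa\to0$, we infer that
\[
\liminf_{\eps\to0}\|h^\eps\|_1^2\ge\eta\int\bigl(2a(\psi,\vp)-a(\vp,\vp)\bigr)\rd m .
\]
As $\vp\to\psi$ in $L^2(m;V_q)$, the right-hand side tends to $\eta\int\|\psi\|_V^2\rd m=\eta^{-1}\int|\del f|_M^2\rd m$.
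Comparing \eqref{eq:epsenergy} with \eqref{eq:limenergy}, we get $\limsup\|f^\eps\|\le\|f\|$.
Hence $f^\eps\to\overline\cR_\alpha g$ strongly in $L^2(\mu)$.
As the limit is unique, the whole sequence converges.

\emph{Step 4: convergence of the processes.}
We apply the Trotter-Kato theorem \cite[Chapter~1, Theorem~6.1]{EK} with the inclusion $L^2(m)\subset L^2(\mu)$.
It turns the convergence of the resolvents into
\[
\mathsf P_{t/\eps^2}\,g\to\overline{\mathsf P}_tg\quad\text{in }L^2(\mu),\quad\text{for all }g\in L^2(m)\text{ and }t\ge0 .
\]
Let $g_1,\dots,g_n$ be bounded functions of $q$.
By induction, $\mathsf P_{t_1/\eps^2}(g_1\mathsf P_{t_2/\eps^2}(g_2\cdots))$ converges in $L^2(\mu)$ to the same expression with $\overline{\mathsf P}$.
These functions are uniformly bounded, so their integrals with respect to $\nu$ converge.
This is the convergence of the finite-dimensional distributions.

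Finally, $M$ is bounded. So \eqref{eq:max}, \eqref{eq:kin} and stationarity give
\[
\E_\mu|k(q_{t/\eps^2})-k(q_{s/\eps^2})|^4\le C_k|t-s|^2\quad\text{for }k\in C^\infty(\bG),
\]
uniformly in $\eps$ and $\delta$.
By Kolmogorov's criterion, the processes are tight under $\bP_\mu$.
The law of the weight $\frac{\mathrm d\nu}{\mathrm d\mu}(X_0)$ does not depend on the parameters, so they are also tight under $\bP_\nu$.
This completes the proof.
\end{proof}

\section{Concluding remarks and further discussion}\label{sec:concl}

We close with the limitations of the results and some open questions.

The proof explains why the boundaries do not affect $\eta(\lambda)$.
The bare viscosity bounds the kernels $h_1^\eps$ in $V_q$, so the no-slip condition survives the limit.
To identify the limit, it then suffices to test with fields that are rigid near the bodies, and their correctors never meet a boundary.
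This density argument gives no rate of convergence.
In particular, it does not detect the expected correction of order $l_0$ to the hydrodynamic size of a body.

Our results concern the model with the cutoff and the counterterm in \eqref{eq:B}, and initial laws that are absolutely continuous with respect to $\mu$.
They do not address deterministic initial velocities or pathwise uniqueness.
Thus Theorem~\ref{thm:wp} treats the geometries left open in \cite{BR} for thermal noise and energy solutions, but not for the strong solutions considered there.

Three dimensions enter through \eqref{eq:sector}.
In the plane, the integral that defines $\omega_{\sigma_E}(0)$ diverges logarithmically at $p=0$, so a different time scale is to be expected.
It would also be interesting to treat unbounded containers, and to let the number of bodies grow with $R$.

\end{document}
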